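# Constructing the fairest random spanning tree in almost-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The deflation theorem of Albin, Clemens, Hoare, Poggi-Corradini, Sit and Tymochko reduces the minimum expected overlap problem for random spanning trees to homogeneous graphs. It does not construct an optimal law on those graphs. We construct an exactly optimal law, with all its trees and their probabilities, in expected time $m^{1+o(1)}$ for every connected graph with $m$ edges. The same bound holds for maximum spanning tree packings and minimum partitions into forests. The main tool is a randomized reduction from minimum-cost flow with spanning tree polytope constraints to $O(\log^2 m)$ ordinary minimum-cost flows. It also solves weighted graphic matroid intersection in almost-linear time.

## 1. Introduction

Let $G=(V,E)$ be a connected loopless multigraph with $n\ge2$ vertices, $m$ edges and positive integer weights $\sigma$. A law $\mu$ on spanning trees has edge probabilities $\eta(e)=\Pr_\mu[e\in T]$. The *minimum expected overlap* (MEO) problem asks for a law minimizing
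$$
\mathbb E\sum_{e\in T\cap T'}\sigma(e)^{-1}=\sum_{e\in E}\frac{\eta(e)^2}{\sigma(e)},
$$
where $T,T'$ are independent with law $\mu$. All optimal laws have the same edge probabilities $\eta^*$.

The main result of Albin et al. [1, Theorems 1.2 and 1.3] is *deflation*. Every graph has a homogeneous core $H$, and the optimal laws on $G$ are the couplings of optimal laws on $H$ and $G/H$. Iterating determines $\eta^*$. It leaves the task of finding an optimal law on each homogeneous piece, for which [1] offers an iterative quadratic programming method.

### 1.1 Previous results

**Edge probabilities.** Deflation is a form of the principal partition. It extends to matroids and polymatroids [2, 3], and $\eta^*$ is Thorup's vector of ideal loads [4]. Cen et al. [5] compute $\eta^*$ in time $nm^{1+o(1)}$. Chandrasekaran and Sagar [6] improved this to $m^{1+o(1)}$. These algorithms do not produce trees realizing $\eta^*$.

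**Approximation and sampling.** A $(1-\epsilon)$-approximate fractional tree packing can be found in time $\tilde O(m/\epsilon^2)$ [7]. The marginal contraction method of Fleischmann, Li, Saranurak and Wang [8], adapted to spanning trees in [6], draws a single tree with nearly prescribed marginals using $O(\log n)$ maximum flows. Neither method gives an exact decomposition or packing.

**Exact constructions.** The best bounds I know are as follows.

| Object | Previous time |
|---|---|
| Optimal law; maximum fractional tree packing | $\tilde O(n^3m)$ [9]; for unit weights, $\tilde O((mn)^{3/2})$ by applying [10] to copies of the edges |
| Minimum partition into forests | $\min\{n^{2+o(1)},m^{4/3+o(1)}\}$ for simple graphs [11] |
| $k$ disjoint spanning trees; $k$ forests with largest union | $\tilde O(m+(kn)^{3/2})$ [10]; $k^3m^{1+o(1)}$ [12] |
| Maximum-weight common forest of two graphs | $\tilde O(m\sqrt n)$ [13] |

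For polynomially bounded integer data, we obtain $m^{1+o(1)}$ in every row.

### 1.2 New results

On an unweighted cycle, the unique optimal law has $m$ trees with $m-1$ edges each. An almost-linear algorithm must therefore describe its trees by their differences.

A *schedule* is a list of pairs $(e,I)$, where $e\in E$ and $I\subseteq[0,1)$ is a half-open rational interval. The intervals of any one edge must be disjoint, and
$$
T(t)=\{e:\ t\in I\text{ for some listed pair }(e,I)\}
$$
must be a spanning tree for every $t\in[0,1)$. The *size* of the schedule is the number of pairs. Its *law* is the law of $T(t)$ for uniform $t$. Sorting the endpoints lists all the trees and their exact probabilities.

A *$k$-schedule* has all endpoints in $\frac1k\mathbb Z$, so it describes a sequence of $k$ trees. Schedules of size $O(m)$ exist by a theorem of van den Heuvel and Thomassé [14]. Our contribution is to construct short schedules quickly.

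**Theorem 1.** Suppose $\sigma\le m^{O(1)}$, and fix $\delta>0$. A randomized algorithm that is always correct and has expected running time $m^{1+o(1)}$ constructs each of the following.

**(a)** A schedule of size $O(m\log m)$ whose law is exactly optimal for MEO and is supported on at most $(1+\delta)m$ trees.

**(b)** For any given positive integer $k\le m^{O(1)}$, a $k$-schedule of size $O(m\log m)$ in which the number $y_e$ of trees containing $e$ is $\lfloor k\eta^*(e)\rfloor$ or $\lceil k\eta^*(e)\rceil$. If $\sigma\equiv1$, these trees minimize $\sum_e\psi(y_e)$ over all $k$-tuples of spanning trees, for every convex $\psi:\mathbb R\to\mathbb R$. In particular, they minimize the total overlap $\sum_{i,j}|T_i\cap T_j|$.

The cycle shows that the support bound in (a) is optimal up to the factor $1+\delta$.

**Corollary 2.** In the same expected time one can construct maximum fractional and integral packings of spanning trees with capacities $\sigma$, given as schedules. For unit weights one can also construct a minimum partition of $E$ into forests and, for any $k$, $k$ disjoint forests with largest union.

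Let $P(G)$ be the convex hull of the indicator vectors $\mathbf 1_T$ of spanning trees. We will apply the next two theorems to many small instances, so we state them with a global size parameter $N\ge2$. *With high probability* means with probability at least $1-N^{-\gamma}$, for any prescribed constant $\gamma$.

**Theorem 3 (exact decomposition).** Let $m\le N$, let $k\le N^{O(1)}$ be a positive integer, and let $c\in kP(G)$ be an integer vector. In time $mN^{o(1)}$ one can find, with high probability, a $k$-schedule of size $O(m\log 2k)$ whose trees satisfy $\mathbf 1_{T_1}+\dots+\mathbf 1_{T_k}=c$. Otherwise the algorithm reports failure.

A *graphic flow problem* consists of:

- a digraph $(W,A)$ with integer bounds $\ell\le u$ and integer costs $w$ on its arcs;
- disjoint nonempty sets $E_1,\dots,E_s\subseteq W$, where $E_i$ is identified with the edge set of a connected loopless multigraph $G_i$;
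- nonzero integers $k_1,\dots,k_s$, and an integer vector $d$ on $W_0=W\setminus\bigcup_iE_i$.

Write $\partial f\in\mathbb R^W$ for the net inflow of $f\in\mathbb R^A$, and put
$$
K=\{d\}\times\prod_i k_iP(G_i),\qquad X=\{f:\ \ell\le f\le u,\ \partial f\in K\}.
$$

**Theorem 4 (graphic flows).** Suppose $X\neq\emptyset$, $M=|W|+|A|\le N$, and all numbers have absolute value at most $N^{O(1)}$. With high probability, an integral vertex of $X$ minimizing $w\cdot f$ can be found using $O(\log^2N)$ minimum-cost flows on networks of size $O(M\log N)$, plus $M\log^{O(1)}N$ further time. The total time is $MN^{o(1)}$.

**Corollary 5.** Given two multigraphs on the same $m$ edges and polynomially bounded integer weights, a maximum-weight common forest can be found with high probability in time $m^{1+o(1)}$.

### 1.3 Ideas and credit

From [8] and [6] we take the idea of updating a random tree by a flow computation, so that its expected error against an unknown dual optimum decreases geometrically. In their networks, the flow through an edge comes from one of its endpoints and goes to a tree edge. Both sides of the edge are thus used to describe a single graph.

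We add three ingredients.

1. A network in which the edges of $G$ are only sources (Section 3). Several such networks can be attached to one flow problem.
2. An argument that the iteration finds the exact primal optimum (Section 4). It uses the isolation technique [15, 16] and potentials in the style of Frank's weight splitting [17].
3. A halving recursion whose total size stays linear at every depth, by a count of face dimensions (Section 5).

## 2. Results used

We work on a RAM with logarithmic word size that can draw uniform integers from polynomial ranges. We use the following known results.

**(F1)** [18, 19] The polytope $P(G)$ consists of the vectors $x\ge0$ with $x(E)=n-1$ and $x(E[S])\le|S|-1$ for all nonempty $S\subseteq V$. Each of its one-dimensional faces is parallel to some $\mathbf 1_e-\mathbf 1_{e'}$. A spanning tree has minimum weight if and only if every non-tree edge weighs at least as much as each edge on its tree path. The reverse inequalities characterize maximum weight.

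**(F2)** (Edmonds–Giles [20]; see [19].) If $K$ is an integral base polyhedron of a submodular function and $\ell,u$ are integral, then $\{f:\ell\le f\le u,\ \partial f\in K\}$ has integral vertices. Integral base polyhedra include integer points and spanning tree polytopes, and are closed under products and multiplication by nonzero integers. Hence the polytope $X$ above is integral.

**(F3)** [21] An integral minimum-cost flow in a network of size $M$, with integer data bounded by $N^{O(1)}$, can be found deterministically in time $M^{1+o(1)}\log^{O(1)}N$.

**(F4)** [6, Theorem 1.1] The *strength* of a weighted graph is the minimum, over vertex partitions $\Pi$ with at least two parts, of the crossing weight divided by $|\Pi|-1$. The *canonical cut hierarchy* is the rooted tree with root $V$ and singleton leaves in which the children of $S$ form the finest minimizing partition of $G[S]$. For polynomially bounded weights it can be computed with high probability in expected time $m^{1+o(1)}$.

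**(F5)** A rational point of $P(G)$ can be written in polynomial time as a convex combination of affinely independent spanning trees. This follows from [9] and Gaussian elimination.

## 3. A flow relaxation around a tree

Fix a spanning tree $T$ of $G$ and an integer $L\ge\log_2n$. Put $\varepsilon=1/(4L)$.

**Clusters.** We use the centroid decomposition of $T$. The only cluster of level 1 is $V$. In each cluster $C$, choose a vertex $r_C$ such that every component of $T[C]-r_C$ has at most $|C|/2$ vertices. Call these components the *branches* of $C$, and order them arbitrarily. The branches with at least two vertices are the clusters of the next level. There are at most $L$ levels, and clusters of the same level are disjoint.

For $v\in C\setminus\{r_C\}$, let $p_C(v)$ be the next vertex on the tree path to $r_C$, and let $\tau_C(v)$ be the tree edge joining $v$ to $p_C(v)$. For $e\in E$, let $C(e)$ be the smallest cluster containing both ends of $e$. Either one end of $e$ is $r_{C(e)}$, or its ends lie in different branches of $C(e)$.

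**The network $\mathcal N(T)$.** There is a node for each $e\in E$, a node $(C,v)$ for each cluster $C$ and $v\in C\setminus\{r_C\}$, a node $[\tau]$ for each $\tau\in T$, and a sink. The arcs are:

| Type | Arc | Capacity |
|---|---|---|
| entry | $e\to(C(e),v)$, for each end $v\ne r_{C(e)}$ of $e$ | $\infty$ |
| climb | $(C,v)\to(C,p_C(v))$, if $p_C(v)\ne r_C$ | $1$ |
| exit | $(C,v)\to[\tau_C(v)]$ | $\infty$ |
| sink | $[\tau]\to\text{sink}$ | $1$ |

The network is acyclic, has size $O(m+n\log n)$, and can be built in time $O(m\log n)$.

Let $Q(T)$ be the set of vectors $z\in\mathbb R^E_{\ge0}$ with $z(E)=n-1$ such that a feasible flow sends $z_e$ units from each node $e$ to the sink. Such a flow saturates all $n-1$ sink arcs. In computations, $\infty$ can be replaced by $n-1$.

**Lemma 6.** $P(G)\subseteq Q(T)$.

*Proof.* Since $Q(T)$ is convex, it suffices to route $\mathbf 1_B$ for a spanning tree $B$. By the max-flow min-cut theorem, we must show that every node set $Z$ not containing the sink has outgoing capacity at least $|B\cap Z|$. We may assume that no infinite arc leaves $Z$.

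Form a multigraph $J$ on $V$ as follows. For each $[\tau]\in Z$, include the edge $\tau$. For each climb arc $(C,v)\to(C,p_C(v))$ leaving $Z$, include an edge between $p_C(v)$ and $r_C$. The number of edges of $J$ equals the outgoing capacity of $Z$.

We claim that $J$ connects $v$ to $r_C$ whenever $(C,v)\in Z$. The exit arc forces $[\tau_C(v)]\in Z$, so $J$ joins $v$ to $p_C(v)$. If $p_C(v)=r_C$, we are done. If $(C,p_C(v))\in Z$, use induction on the distance to $r_C$. Otherwise the climb arc leaves $Z$, and $J$ joins $p_C(v)$ to $r_C$.

The entry arcs now show that $J$ connects the two ends of every $e\in B\cap Z$. Since $B\cap Z$ is a forest, it has at most as many edges as $J$. ∎

**Lemma 7.** Given $z\in Q(T)$ and a flow routing it, one can sample a spanning tree $T'$ of $G$ with
$$
\mathbb E\,\mathbf 1_{T'}=(1-\varepsilon)\mathbf 1_T+\varepsilon z
$$
using $O(m+n\log n)$ arithmetic operations and random choices.

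*Proof.* Choose a level uniformly from $\{1,\dots,L\}$. In each cluster $C$ of that level, carry out the following steps.

*Selecting arcs.* Let $\alpha_v$ and $\lambda_v$ be the flows on the exit and climb arcs leaving $(C,v)$, with $\lambda_v=0$ if there is no climb arc. Both are at most 1, and the inflow of $(C,v)$ is $\alpha_v+\lambda_v$. Process the vertices of $C\setminus\{r_C\}$ in order of increasing distance from $r_C$.

- The vertex $v$ is *called* if its parent selected the climb arc leaving $(C,v)$.
- If $v$ is not called, it is *cut* with probability $\alpha_v/(2-\lambda_v)\le1$.
- If $v$ is called or cut, it selects one arc entering $(C,v)$, with probability proportional to that arc's flow.

By induction, $v$ is called with probability $\lambda_v/2$ and cut with probability $\alpha_v/2$. Each arc entering $(C,v)$ is therefore selected with probability half its flow, which continues the induction.

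*Forming swaps.* Start at a cut vertex $v$ and follow the selected climb arcs downwards. We reach a vertex $v'$, possibly $v$ itself, that selected an entry arc from some edge $e=v'v''$. This defines the swap "remove $\tau_C(v)$ and add $e$". Each cut vertex and each selected entry arc belongs to exactly one swap.

Call the swap *left* if $v''=r_C$ or the branch of $v''$ precedes that of $v'$. Otherwise call it *right*. Toss an independent fair coin, and perform either all left swaps or all right swaps. Let $T'$ be the edge multiset obtained after treating all clusters of the level.

*The result is a tree.* Suppose the left swaps are performed in $C$. Delete their tree edges from $T[C]$, and consider a component not containing $r_C$. It lies in one branch, and its top vertex $v$ belongs to a performed swap. The vertices below $v$ on the path to $v'$ were called, so they were not cut. Hence the component contains $v'$, and the added edge joins it to $r_C$ or to an earlier branch.

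By induction on the order of the branches, all of $C$ is connected to $r_C$. For right swaps, use the reverse order. Thus $T'$ is connected and has $n-1$ edges counted with multiplicity, so it is a spanning tree.

*The mean is correct.* An entry or exit arc with flow $\varphi$ takes part in a performed swap with probability $\frac1L\cdot\frac{\varphi}{2}\cdot\frac12=\varepsilon\varphi$. The entry arcs from $e$ carry total flow $z_e$, and the exit arcs into $[\tau]$ carry total flow 1. The expected additions are therefore $\varepsilon z$, and the expected removals are $\varepsilon\mathbf 1_T$. ∎

## 4. Graphic flows: proof of Theorem 4

The following dual certificate is used only in the analysis.

**Lemma 8.** Suppose $f^*$ minimizes $g\cdot f$ over $X$, where $g\in\mathbb Z^A$. There is $\pi\in\mathbb Z^W$ with $\|\pi\|_\infty\le|W|\,\|g\|_\infty$ such that
$$
\pi\cdot(b-\partial f^*)\ge0\quad\text{for all }b\in K, \tag{1}
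$$
$$
\pi\cdot(\partial f-\partial f^*)\le g\cdot(f-f^*)\quad\text{whenever }\ell\le f\le u. \tag{2}
$$

*Proof.* Consider minimizing $g\cdot f$ subject to $\ell\le f\le u$, $b\in K$ and $b=\partial f$. Linear programming duality gives a real multiplier $\bar\pi$ for the last equation that satisfies (1) and (2).

Condition (2) says that, for each arc $a$ from $v$ to $v'$,
$$
\pi(v')-\pi(v)\le g_a\ \text{ if }f^*_a<u_a,\qquad \pi(v')-\pi(v)\ge g_a\ \text{ if }f^*_a>\ell_a.
$$
Add the constraint $\pi(e)\le\pi(e')$ whenever $e,e'$ lie in the same $E_i$ and $\bar\pi(e)\le\bar\pi(e')$.

This system of difference constraints is satisfied by $\bar\pi$, and its right-hand sides are integers bounded by $\|g\|_\infty$. Shortest-path distances in its constraint graph give an integer solution $\pi$ with the required bound.

By (F1), a tree of $G_i$ that is minimum (or maximum) for $\bar\pi$ remains so for $\pi$. So every vertex of $K$ minimizing $\bar\pi$ also minimizes $\pi$. Since $\partial f^*$ is a convex combination of such vertices, (1) holds. ∎

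### Making the optimum unique

Let $U=\max\{1,\|u-\ell\|_\infty\}$ and $R=\lceil 2|A|UN^\gamma\rceil$. Draw independent uniform numbers $\xi_a\in\{1,\dots,R\}$, and put
$$
\tilde w=(|A|UR+1)\,w+\xi.
$$
Two points of $X$ differ in $\xi$-cost by at most $|A|UR$. So an integer point minimizing $\tilde w$ also minimizes $w$.

Fix all coordinates of $\xi$ except $\xi_a$. The minimum of $\tilde w\cdot f$ over the integer points of $X$ is a concave piecewise linear function of $\xi_a$, with integer slopes in $[\ell_a,u_a]$. It has at most $U$ breakpoints, and two minimizers can differ on $a$ only at a breakpoint.

Hence, with probability at least $1-|A|U/R\ge1-N^{-\gamma}/2$, there is a unique integer minimizer $f^*$. By (F2), it is the unique minimizer over $X$ and is a vertex. From now on, fix such a $\xi$.

### The algorithm

Use $L=\lceil\log_2(N+1)\rceil$ and $\varepsilon=1/(4L)$ for all the graphs $G_i$. Start with an arbitrary spanning tree $T_i$ of each $G_i$. In round $t=0,1,\dots,t_0$, do the following.

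1. Find $f_t$ minimizing $\tilde w\cdot f$ subject to
$$
\ell\le f\le u,\qquad \partial f|_{W_0}=d,\qquad \partial f|_{E_i}\in k_iQ(T_i)\ \text{ for all }i.
$$
2. Replace each $T_i$ by the random tree of Lemma 7, with $z=\partial f_t|_{E_i}/k_i$.

Return $f_{t_0}$, where $t_0=O(\log^2N)$ is chosen below.

Step 1 is an ordinary minimum-cost flow problem. Attach $\mathcal N(T_i)$ to the nodes $E_i$, with zero costs and with capacities multiplied by $|k_i|$. Reverse its arcs if $k_i<0$. Prescribe net inflow $k_i(|V(G_i)|-1)$ at its sink, and conservation at its other nodes, including those of $E_i$. The resulting network has size $O(M\log N)$ and polynomially bounded integer data. The flow on each attached network, divided by $|k_i|$, is the routing needed in step 2.

### Analysis

By Lemma 6, $f^*$ is feasible in step 1, so
$$
\tilde w\cdot(f_t-f^*)\le0. \tag{3}
$$
Let $b_t\in K$ equal $d$ on $W_0$ and $k_i\mathbf 1_{T_i}$ on $E_i$, using the trees at the start of round $t$. Let $\mathbb E_t$ denote expectation given the earlier rounds. Lemma 7 gives
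$$
\mathbb E_t\,b_{t+1}=(1-\varepsilon)b_t+\varepsilon\,\partial f_t. \tag{4}
$$
In particular, the right side of (4) lies in $K$.

Let $q$ range over the $2|A|$ vectors $\pm\mathbf 1_a$, and put $g^q=U\tilde w+q$. For an integer point $f\neq f^*$ of $X$, we have $U\tilde w\cdot(f-f^*)\ge U$ and $|q\cdot(f-f^*)|\le U$. By (F2), $f^*$ therefore minimizes every $g^q$ over $X$. Let $\pi^q$ be given by Lemma 8, and define
$$
\Phi_t=\sum_q\pi^q\cdot(b_t-\partial f^*).
$$
By (1), each summand is a nonnegative integer. The bound in Lemma 8 gives $\Phi_0\le N^{O(1)}$.

Since $\sum_qg^q=2|A|U\tilde w$, relations (4), (2) and (3) give
$$
\begin{aligned}
\mathbb E_t\,\Phi_{t+1}
&=(1-\varepsilon)\Phi_t+\varepsilon\sum_q\pi^q\cdot(\partial f_t-\partial f^*)\\
&\le(1-\varepsilon)\Phi_t+2\varepsilon|A|U\,\tilde w\cdot(f_t-f^*)\\
&\le(1-\varepsilon)\Phi_t.
\end{aligned}
$$
By Markov's inequality, a suitable $t_0=O(\varepsilon^{-1}\log N)=O(\log^2N)$ gives $\Pr[\Phi_{t_0}\neq0]\le N^{-\gamma}/2$.

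It remains to show that $\Phi_t=0$ implies $f_t=f^*$. If $\Phi_t=0$, every summand vanishes. Applying (1) to the right side of (4) then gives $\pi^q\cdot(\partial f_t-\partial f^*)\ge0$. By (2) and (3),
$$
0\le g^q\cdot(f_t-f^*)\le q\cdot(f_t-f^*).
$$
This holds for every $q=\pm\mathbf 1_a$, so $f_t=f^*$. The time bound follows from (F3). ∎

**Proof of Corollary 5.** Discard edges that are loops in either graph, and then discard isolated vertices. Let $V_1,V_2$ be the remaining vertex sets. Form $G_i$ by adding to the $i$th graph an apex joined to all of $V_i$. A set of original edges is a forest exactly when apex edges extend it to a spanning tree of $G_i$.

Take $k_1=1$ and $k_2=-1$. For each original edge, add an arc from its copy in $E_2$ to its copy in $E_1$, with cost equal to minus its weight. Add one further node with net inflow $|V_2|-|V_1|$. Give it zero-cost arcs from the apex edges in $E_2$ and to the apex edges in $E_1$. All arcs have bounds $[0,1]$.

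The sets of original edges used by integral feasible flows are exactly the common forests. Apply Theorem 4. ∎

## 5. Exact decomposition: proof of Theorem 3

For $x\in P(G)$, let $F(x)$ be the smallest face of $P(G)$ containing $x$. Write $\dim x$ for its dimension.

**Lemma 9.**

**(i)** At most $2\dim x$ coordinates of $x$ lie strictly between 0 and 1.

**(ii)** Let $k=k_1+k_2$ with $k_1,k_2>0$, and let $y$ be a vertex of
$$
Y=\{y:\ y\in k_1P(G),\ c-y\in k_2P(G)\}.
$$
Then $\dim(y/k_1)+\dim\big((c-y)/k_2\big)\le\dim(c/k)$.

*Proof.* (i) The direction space of a polytope is spanned by the directions of its one-dimensional faces. By (F1), that of $F(x)$ has a basis of $\dim x$ vectors of the form $\mathbf 1_e-\mathbf 1_{e'}$. These involve at most $2\dim x$ coordinates. Every other coordinate is constant on $F(x)$, so it equals 0 or 1.

(ii) The point $c/k$ is a convex combination of $y/k_1$ and $(c-y)/k_2$ with positive coefficients. So $F(c/k)$ contains the smallest faces of both points. Suppose their direction spaces shared a nonzero vector $h$. Then $y\pm\zeta h\in Y$ for small $\zeta>0$, and $y$ would not be a vertex. The two spaces therefore meet only in 0, and the inequality follows. ∎

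The following procedure takes a graph $H$, an integer vector $c\in kP(H)$ and an interval $I$. The first call has $H=G$ and $I=[0,1)$.

**Split$(H,c,k,I)$**

1. Delete the edges with $c_e=0$. Output $(e,I)$ for each edge with $c_e=k$, and contract these edges. Call the resulting graph $H'$ and the restricted vector $c'$.
2. If $H'$ has no edges, stop.
3. Put $k_1=\lfloor k/2\rfloor$ and $k_2=\lceil k/2\rceil$. Find an integral vertex $y$ of $Y=\{y:\ y\in k_1P(H'),\ c'-y\in k_2P(H')\}$.
4. Divide $I$ into intervals $I_1,I_2$ in the ratio $k_1:k_2$. Call Split$(H',y,k_1,I_1)$ and Split$(H',c'-y,k_2,I_2)$.

**The steps are well defined.** Write $c/k$ as a convex combination of trees. Each of these trees contains all contracted edges and no deleted edge, and each remaining edge lies in one of them. Hence the contracted edges form a forest, $H'$ is connected and loopless, and $c'\in kP(H')$. If $k=1$, no edge remains.

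The polytope $Y$ contains $(k_1/k)c'$, so it is nonempty. To express it as a graphic flow problem, take $G_1$ and $G_2$ to be copies of $H'$. For each edge $e$, add a node with net outflow $c'_e$, and arcs with bounds $[0,c'_e]$ to the two copies of $e$. The feasible flows are the pairs $(y,c'-y)$ with $y\in Y$. Theorem 4 with $w=0$ therefore performs step 3.

**Size and time.** The polytope $P(H')$ is affinely identified with a face of $P(H)$ containing $c/k$. So step 1 does not change $\dim(c/k)$, which we call the *dimension of the call*.

By Lemma 9(ii), the dimensions of the two children of a call sum to at most its own dimension. The first call has dimension at most $m-1$. By Lemma 9(i),
$$
\text{the graphs }H'\text{ at any one depth have at most }2m\text{ edges in total.} \tag{5}
$$
The inputs at the next depth thus have at most $4m$ edges in total. Step 3 is performed at no more than $\lceil\log_2k\rceil$ depths. So the output has size $O(m\log2k)$, and the time is $mN^{o(1)}$. By a union bound, all applications of Theorem 4 succeed with high probability.

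**Correctness.** Report failure if the time or size bound is exceeded, or if one of these checks fails:

- each $y$ is integral, with $0\le y\le k_1$ and $0\le c'-y\le k_2$;
- each contracted set is a forest;
- each graph $H'$ at which the procedure stops is a single vertex.

Suppose all checks pass. For each $t$, the calls whose intervals contain $t$ form a path from the root of the recursion to a leaf. Along this path, successive forests are contracted until one vertex remains. Their union $T(t)$ is a spanning tree.

An edge that has been output appears in no descendant call, so its intervals are disjoint. Finally, induction from the leaves shows that a call and its descendants give $e$ total length $|I|c_e/k$. This proves Theorem 3. ∎

## 6. Optimal laws: proof of Theorem 1

Take $N=m+1$. Compute the hierarchy in (F4), merging parallel edges for this step only.

For an internal node $S$, let $H_S$ be the graph obtained from $G[S]$ by shrinking each child of $S$ to a vertex and discarding loops. Let $n_S$ be its number of vertices and $E_S$ its edge set. The sets $E_S$ partition $E$, and ancestor queries build all the $H_S$ in near-linear time. These graphs are the homogeneous pieces of the deflation. Put
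$$
\theta_S=\frac{\sigma(E_S)}{n_S-1},\qquad \rho(e)=\frac1{\theta_S},\qquad \eta(e)=\frac{\sigma(e)}{\theta_S}\qquad(e\in E_S).
$$

The next two properties and Lemma 10 are known [1, 2, 4]. We include the short proofs because they also certify our output.

**(H1)** $\theta_{S'}\ge\theta_S>0$ whenever $S'$ is an internal child of $S$.

Otherwise, refining the partition of $S$ by that of $S'$ would lower its ratio. Also $\theta_V\geq1$, because $G$ is connected.

**(H2)** $\eta|_{E_S}\in P(H_S)$.

We have $\eta(E_S)=n_S-1$. Merging a nonempty proper set $Z$ of children gives another partition of $S$, so
$$
\sigma(E_S)-\sigma(E_S[Z])\ge\theta_S(n_S-|Z|).
$$
This says $\eta(E_S[Z])\le|Z|-1$, and (F1) applies.

Call an edge set *layered* if it is the union of one spanning tree of each $H_S$.

**Lemma 10.** Assume (H1) and (H2). Every layered set is a spanning tree of $G$, and it has minimum weight for every edge weighting that is a nondecreasing function of $\rho$. Moreover, $\eta=\eta^*$.

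*Proof.* By induction from the leaves, a layered set restricts to a spanning tree of every $G[S]$. The tree path of an edge $e\in E_S$ thus stays in $G[S]$, where $\rho\le\rho(e)$ by (H1). Minimality follows from (F1).

By (H2), $\eta$ is a convex combination of layered trees, so it minimizes $\rho\cdot x$ over $P(G)$. For any $x\in P(G)$,
$$
\sum_e\frac{x_e^2-\eta(e)^2}{\sigma(e)}=2\rho\cdot(x-\eta)+\sum_e\frac{(x_e-\eta(e))^2}{\sigma(e)}\ge0,
$$
with equality only for $x=\eta$. ∎

### Part (a)

Apply Theorem 3 to each $H_S$, with
$$
k=\sigma(E_S),\qquad c=(n_S-1)\,\sigma|_{E_S}.
$$
This is allowed by (H2). The union of the resulting lists is a schedule of layered trees with edge probabilities exactly $\eta^*$. Its law is therefore optimal. Its size is $O(m\log m)$, and the total time is $\sum_S|E_S|N^{o(1)}=m^{1+o(1)}$.

To obtain the support bound, let $D=\lceil\log_2\sigma(E)\rceil$ and change step 2 of Split. Stop as soon as $H'$ has at most $2D/\delta$ edges. Decompose $c'/k$ by (F5), check the decomposition directly, and divide $I$ among its trees according to their coefficients. This takes polylogarithmic time per stopped call.

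A stopped call of dimension $j$ uses at most $j+1$ trees, since they are affinely independent and lie in a face of dimension $j$. It has at most $2j$ edges, and also at most $2D/\delta$ edges. So it creates at most $j$ new endpoints and $O(j\log m)$ new pairs. By Lemma 9(ii), the dimensions of all stopped calls, over all $S$, sum to at most $m-1$. The size therefore remains $O(m\log m)$.

Every other call has more than $2D/\delta$ edges and creates one new endpoint. Such calls occur at no more than $D$ depths. By (5), summed over $S$, there are at most $\delta m$ of them.

Thus $(0,1)$ contains at most $m-1+\delta m$ endpoints, and the law has at most $(1+\delta)m$ trees.

### Part (b)

For each $S$, use Theorem 4 to find an integer vector $y\in kP(H_S)$ with
$$
\lfloor k\eta(e)\rfloor\le y_e\le\lceil k\eta(e)\rceil.
$$
The graphic flow problem has one further node, with net outflow $k(n_S-1)$ and an arc with these bounds to each $e\in E_S$. It is feasible by (H2). Decompose each $y$ by Theorem 3 and take the union of the lists. This gives $k$ layered trees with the required edge counts.

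Now let $\sigma\equiv1$, so that $\rho=\eta$, and let $\psi$ be convex. Put
$$
h_e=\psi(\lfloor k\eta(e)\rfloor+1)-\psi(\lfloor k\eta(e)\rfloor).
$$
By convexity, $\psi(j)\ge\psi(y_e)+h_e(j-y_e)$ for every integer $j$. Also, $h_e$ is a nondecreasing function of $\rho(e)$, so our trees all have minimum $h$-weight by Lemma 10. If $y'$ is the vector of edge counts of any other $k$ spanning trees, then
$$
\sum_e\psi(y'_e)-\sum_e\psi(y_e)\ge h\cdot(y'-y)\ge0.
$$
Taking $\psi(j)=j^2$ gives the statement about total overlap.

### Removing the error probability

Lemma 10 applies to any hierarchy of partitions satisfying (H1) and (H2). We check (H1) directly, and the checked schedules from part (a) certify (H2). For part (b), we first run part (a), and we also check the bounds on $y$.

Restart if a check fails or a suitable $m^{1+o(1)}$ time limit is exceeded. Each attempt succeeds with probability at least $1/2$. The output is then always correct, and the expected time is $m^{1+o(1)}$. ∎

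### Proof of Corollary 2

*Packing.* Every spanning tree contains at least $n_V-1$ edges of $E_V$, so no packing has value above $\theta_V$. By (H1), $\theta_V\eta^*\le\sigma$. The law from part (a), multiplied by $\theta_V$, is therefore a maximum fractional packing. Part (b) with $k=\lfloor\theta_V\rfloor$ has $y\le\sigma$, so it gives a maximum integral packing.

*Partition into forests.* Let $\sigma\equiv1$. By (H1), the largest value $\theta_{\max}$ is attained at a node $S$ whose children are singletons. There $|E[S]|=\theta_{\max}(|S|-1)$, so at least $\lceil\theta_{\max}\rceil$ forests are needed. Part (b) with $k=\lceil\theta_{\max}\rceil$ has $y_e\ge1$ for every edge. Assign each edge to the first tree containing it.

*Largest union of $k$ forests.* We may assume $k\le m$. Every forest extends to a spanning tree, and part (b) with $\psi(j)=-\min\{j,1\}$ maximizes the union of $k$ spanning trees. Assign each covered edge to the first tree containing it. ∎

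**Scope.** The algorithms are randomized, and the time bounds assume polynomially bounded integer data. The algorithm of [9], though slower, is deterministic and strongly polynomial. The arborescence packing problem raised in [8] is not settled here.
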